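\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\Om}{\Omega}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title[Minimal surfaces with non-empty free boundary]{Minimal surfaces with non-empty free boundary in every compact three-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact Riemannian 3-manifold $M$ with non-empty boundary contains a connected, properly immersed minimal surface which has non-empty boundary and meets $\partial M$ orthogonally along it. No convexity, curvature or genericity assumption is made. The surface can be taken $\epsilon$-dense in $M$, with boundary $\epsilon$-dense in $\partial M$, for any $\epsilon>0$. It has no branch points, but we do not obtain embeddedness. The proof does not use min-max theory. We fasten many non-minimal surfaces together with small minimal surfaces having four catenoidal ends, and we find an equilibrium by degree theory.
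\end{abstract}
\maketitle

\section{Background and motivation}

Manifolds and metrics are smooth up to the boundary throughout. We are concerned with the following problem.

\begin{question}
Let $(M^3,g)$ be compact, with $\partial M\neq\emptyset$. Is there a minimal surface in $M$ which has non-empty boundary, meets $\partial M$ orthogonally along that boundary, and has no other point in $\partial M$?
\end{question}

An immersion $\iota:\Sigma\to M$ of a compact surface is \emph{proper} if $\iota^{-1}(\partial M)=\partial\Sigma$ and $\iota$ is transversal to $\partial M$. Branch points are not allowed. It is a critical point of area among proper immersions exactly when it is minimal and orthogonal to $\partial M$. We then call it a \emph{free boundary minimal surface}.

The problem goes back to Courant \cite{Cou}. The mapping methods of Struwe \cite{Str} and Fraser \cite{Fra} give possibly branched disks, which can pass through $\partial M$ in the absence of convexity. Gr\"uter and Jost \cite{GJ} found an embedded disk in every strictly convex body. M.~Li \cite{Li} posed the problem for embedded surfaces in an arbitrary $M$ and attacked it by min-max. His theorem allows the surface to be closed, and, as Li and Zhou explain in \cite{LZ}, properness can be lost in the limit. The min-max theorem of \cite{LZ} gives a smooth embedded solution in every $M$, but its boundary may be empty and its interior may touch $\partial M$. The same two caveats apply to the infinitely many solutions of Z.~Wang \cite{W2}. There are manifolds in which every solution realizing the first width misses the boundary \cite[Appendix D]{BLPS}. One dimension lower, Bos \cite{Bos} found planar domains with no orthogonal chord.

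Wang \cite[Question 1.1]{W1} asked whether a solution with non-empty boundary always exists. He proved that for a \emph{generic} metric the boundaries of embedded solutions are dense in $\partial M$. Generic density in $M$ is due to Guang, Li, Wang and Zhou \cite{GLWZ}. Both proofs follow Irie, Marques and Neves \cite{IMN} in perturbing the metric, so they give no information about a given one. Whether genericity can be removed from such density theorems was asked, for closed manifolds, in \cite{MNS}.

We answer \textbf{Question 1}, and the corresponding density question, for every metric in the class of immersed surfaces.

\begin{theorem}\label{main}
Let $(M^3,g)$ be a compact connected Riemannian manifold with $\partial M\ne\emptyset$, and let $\epsilon>0$. There is a smooth, compact, connected, properly immersed free boundary minimal surface $\Sigma$ such that
\begin{itemize}
\item[(i)] every point of $\partial M$ is within distance $\epsilon$ of $\partial\Sigma$;
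\item[(ii)] every point of $M$ is within distance $\epsilon$ of $\Sigma$.
\end{itemize}
\end{theorem}

The image of a compact surface is nowhere dense, so letting $\epsilon\to0$ gives the following.

\begin{corollary}
Every such $M$, and in particular every smooth compact connected domain in $\R^3$, contains infinitely many geometrically distinct connected, properly immersed free boundary minimal surfaces which have boundary on every component of $\partial M$.
\end{corollary}

Our surfaces intersect themselves, and we have no bound on their genus. The embedded form of Question 1, with non-empty boundary, is not settled here.

Several ideas in the proof come from elsewhere. Representing a small neck by a logarithmic source is the basis of Kapouleas's doubling constructions \cite{Kap}, and our local gluing is a matching of Cauchy data as in Mazzeo and Pacard \cite{MP}. The necks are the $4$-noids studied in \cite{JM,KUY,CR}. Correcting an underdetermined system with compact support is familiar from Corvino and Schoen \cite{CS}. The a priori estimate uses the compactness method of Avellaneda and Lin \cite{AL}, in the blow-up form of Simon \cite{Sim}.

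The paper is organized as follows. Section 2 explains the mechanism on an example, and Section 3 contains definitions. In Section 4 we reduce Theorem \ref{main} to two propositions. The first, on stationary varifolds made of foliations, is proved in Section 5. The second turns such a varifold into a minimal surface and is proved in Sections 6--8. The appendices treat the $4$-noids and the local gluing.

\section{An example}

This section is motivation only. If $M$ is a closed manifold with a small ball removed, Question 1 asks for a minimal surface passing through a prescribed place. Min-max classes do not detect this, since a thin tube joins any surface to $\partial M$ at almost no cost. We shall instead choose the position of the surface first and make it minimal afterwards.

Consider four planes $\langle x,\nu_i\rangle=u_i$ in $\R^3$, where $\sum a_i\nu_i=0$ and $\sum a_i^2=1$. They have a common point exactly when $\ell=\sum a_iu_i$ vanishes. If $\ell$ is small, their unit disks can be replaced by a minimal surface with four catenoidal ends, scaled by a factor $s$ with $\ell\approx s\log(1/|s|)$. This surface pulls on the $i$-th plane with force $2\pi sa_i$, so it acts as a spring on $\ell$. We call it a \emph{rivet}. Its position is fixed by the transversality of the planes, and $s$ may have either sign or be zero.

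If many surfaces are riveted together everywhere, they can only move as one body, along an ambient vector field. They no longer have to be minimal. It is enough that their mean curvature vectors add up to zero.

Near $\partial M$ this fails. Oblique surfaces cannot reach the boundary, and orthogonal ones have almost coplanar normals. We therefore leave a collar free of rivets, in which the surfaces are half-catenoids. The riveted body is held by these half-catenoids through a nonlocal boundary condition.

\section{Definitions and preliminaries}

Put $z=\operatorname{dist}(\cdot,\partial M)$, $\Om_t=\{z>t\}$ and $\Gamma_t=\{z=t\}$. For a small $b>0$ we write $\Om=\Om_b$ and $\Gamma=\Gamma_b$. Let $\kk$ be the space of Killing fields tangent to $\partial M$. On a surface with unit normal $\nu$, we write $X^\perp$ for the function $\langle X,\nu\rangle$.

\subsection{Good quadruples}

\begin{definition}
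Unit vectors $\nu_1,\dots,\nu_4\in\R^3$ form a \emph{good quadruple} if any three are independent and the following holds, where $\sum a_i\nu_i=0$ and $\sum a_i^2=1$. There is a complete immersed minimal four-punctured sphere $\mathcal N$ whose $i$-th end is a graph
\[
\langle x,\nu_i\rangle=a_i\log|x'|+c_i+O(|x'|^{-1}),\qquad x'=x-\langle x,\nu_i\rangle\nu_i,
\]
and whose only bounded Jacobi fields come from translations.
\end{definition}

\begin{proposition}\label{noids}
The good quadruples contain a dense open set, invariant under rotations, permutations and changes of sign, on which $\mathcal N$ can locally be chosen to depend smoothly on the quadruple.
\end{proposition}

The proof is in Appendix A. From now on ``good'' refers to this open set. A finite set of unit vectors is \emph{rich} if
\begin{itemize}
\item[(a)] any four of its elements form a good quadruple;
\item[(b)] every unit vector forms a good quadruple with three of its elements;
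\item[(c)] no non-zero cubic form vanishes on it.
\end{itemize}
Richness is an open condition. Every non-empty open subset $O$ of the sphere contains a rich set. Indeed, by density and rotation invariance, each unit vector forms a good quadruple with a triple in $O$. Finitely many triples suffice for (b). We add vectors to obtain (c), and perturb to obtain (a).

\subsection{Stacks and designs}

Dilate Fermi coordinates centered at $y\in\partial M$ by $1/b$. As $b\to0$ they converge to a Euclidean half-space, which contains the half-catenoids
\[
|x'|=\tau\cosh(x_3/\tau),\qquad 0\le x_3\le3,\quad 10\le\tau\le20 .
\]
Varying $\tau$ gives a positive Jacobi field, so they are strictly stable with the upper circle fixed. By the implicit function theorem, for small $b$ they perturb to minimal annuli $C(y,\tau)\subset\{z\le3b\}$ with the same upper circle, orthogonal to $\partial M$. After dilation these converge smoothly to the model, together with their derivatives in the parameters. Hence they are strictly stable, are transversal to the $\Gamma_t$, and form a foliation for fixed $y$. The normals of the annuli through a point of $\Gamma$ fill an open set. Through each point of $\partial M$, in each direction, pass two annuli whose boundary curves have different geodesic curvatures.

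\begin{definition}
A \emph{stack} is a pair $(f,w)$, where $f$ is a proper submersion of class $H^{22}_{\rm loc}$ from an open subset of $M$ onto an open interval, and $w\ge0$ is smooth with compact support in that interval. We require that there be points $y_1,\dots,y_n\in\partial M$, $n\geq0$, such that in $\{z\le b\}$ the leaf $f^{-1}(\tau)$ is the disjoint union of the $C(y_i,\tau)$. This is the \emph{outer part} of the leaf. A \emph{design} is a finite collection of stacks, identified with the varifold
\[
V=\sum_j\int|f_j^{-1}(t)|\,w_j(t)\,dt .
\]
\end{definition}

The $j$-th stack has normal $\nu_j=\nabla f_j/|\nabla f_j|$, density $m_j=w_j(f_j)|\nabla f_j|$ and mean curvature $H_j=\Div\nu_j$. For $Y$ tangent to $\partial M$,
\[
\delta V(Y)=\int_M\langle\bH(V),Y\rangle,\qquad \bH(V)=\sum_j m_jH_j\nu_j .
\]
We call $\bH(V)$ the \emph{force}. It vanishes outside $\Om$. A design is \emph{smooth} if all $f_j$ are, and \emph{stationary} if its force is zero. It is \emph{rich} if at each $x\in\overline\Om$ the vectors $\nu_j(x)$ with $m_j(x)>0$ contain a rich set.

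\subsection{Graphs and the second variation}

Around each leaf $S$ we use coordinates $(y,t)$ with $\langle\partial_t,\nu\rangle=1$ on $S$. They are Fermi coordinates on $\{z\ge b/2\}$. Near $\partial M$ we let $y$ consist of $z$ and a function constant on the normal geodesics of $\partial M$, and we put $t=(f-f(S))/|\nabla f|(y)$. Then a graph $t=u(y)$ is orthogonal to $\partial M$ exactly when $u$ satisfies a linear Robin condition. This condition is always imposed.

Let $\M(u)$ be the Euler--Lagrange operator of the area of the graph. Then $\M(0)=H$, and we write $J$ for the linearization at $0$. If $\|u\|_{C^1}\le\varepsilon$, then
\begin{multline}\label{weak}
\int\M(u)\phi=\int \big(H\phi+\langle\nabla u,\nabla\phi\rangle\big)\\
+O\Big(\int\varepsilon|\nabla u||\nabla\phi|+|u||\nabla\phi|+|\nabla u||\phi|+|u||\phi|\Big).
\end{multline}
The same holds for $J$, without $H$. In Fermi coordinates,
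\begin{equation}\label{quad}
\M(u)-H-Ju=O\big((|u|+|\nabla u|^2)|\nabla^2u|+u^2+|\nabla u|^2\big).
\end{equation}
The first variation of the graph along a field $Y$ tangent to $\partial M$ is
\begin{equation}\label{fv}
\int\M(u)\,(Y^t-Y^y\cdot\nabla u).
\end{equation}
If $Y$ vanishes near $\partial M$, we write its linearization at $u=0$ as $\int u\,\cL Y$. Here $\cL Y=-\Delta Y^\perp$ up to lower order terms, and $\cL Y=JY^\perp$ where the leaf is minimal.

For $\mu\ge0$, let $P_\mu h$ be the solution of $(J+\mu)U=0$ on the outer part of a leaf with $U=h$ on $\Gamma$. By strict stability $0\le P_\mu\le P_0$. The Poisson kernel of $P_0$ is at most $Cd/(d^2+|y-y'|^2)$, where $d=b-z$.

Given a continuous field $X$ on $\overline\Om$, put $U=X^\perp$ in $\Om$ and $U=P_\mu X^\perp$ on the outer parts. For smooth $Y$ vanishing near $\partial M$ define
\begin{equation}\label{Q}
Q_{V,\mu}(X,Y)=\int\big(U\,\cL Y+\mu\,UY^\perp\big)\,dV .
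\end{equation}
If $X$ is smooth, integration by parts along the leaves gives
\begin{multline}\label{Q2}
Q_{V,\mu}(X,Y)=\int_\Om\big(\langle\nabla X^\perp,\nabla Y^\perp\rangle+\mu X^\perp Y^\perp\big)\,dV\\
+\int_\Om q(X,Y)+\int_\Gamma\langle\mathcal D_\mu X,Y\rangle ,
\end{multline}
where $|q|\le C(|X||\nabla Y|+|\nabla X||Y|+|X||Y|)$. The operator $\mathcal D_\mu$ is the weighted sum of the Dirichlet-to-Neumann operators of the outer parts. Each summand is a smooth family of first order pseudodifferential operators along circles. Hence $\mathcal D_\mu$, and its commutators with vector fields on $\Gamma$, map $H^s(\Gamma)$ to $H^{s-1}(\Gamma)$. It is bounded below on $L^2(\Gamma)$. In particular $Q_{V,\mu}$ extends to a bounded form on $H^1(\Om)$, linear in $V$. We put $Q_V=Q_{V,0}$.

We use the inequality of Ne\v cas \cite{Nec}: on a smooth bounded domain, for every integer $k$,
\begin{equation}\label{necas}
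\|v\|_{H^k}\le C\big(\|\nabla v\|_{H^{k-1}}+\|v\|_{H^{k-1}}\big).
\end{equation}

\begin{lemma}\label{form}
Let $V$ be rich and stationary.
\begin{itemize}
\item[(i)] $Q_{V,\mu}$ is symmetric, $Q_{V,\mu}\ge Q_V$, and $Q_V(X,X)\ge c\|X\|_{H^1}^2-C\|X\|_{L^2}^2$.
\item[(ii)] Suppose $X$ is continuous on $\overline\Om$ and the functional $Q_{V,\mu}(X,\cdot)$ defined by \eqref{Q} is bounded on $L^2(\Om)$. Then $X\in H^1(\Om)$, and \eqref{Q} agrees with \eqref{Q2}.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The form is the second variation of $V$, plus $\mu\int U^2dV$, minimized over the displacements of the outer parts. This gives the first two claims. A matrix which has all the vectors of a rich set as eigenvectors is scalar, by (c). So the first term of \eqref{Q2} controls the trace-free part of the full matrix $\nabla X$. Up to lower order terms, $\nabla\Div X$ is a combination of derivatives of this trace-free part. Now apply \eqref{necas}.

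(ii) Green's formula gives
\[
Q_{V,\mu}(X,Y)=\int_\Om\langle X,LY\rangle+\int_\Gamma\langle X,(\partial_L+\mathcal D_\mu)Y\rangle ,
\]
with $L$ elliptic and $\partial_L$ a conormal derivative. By uniform approximation this holds for continuous $X$, and then for all $Y\in H^2$.

For large $C$ and $0\le t\le1$, consider the map
\[
Y\mapsto\big((L+C)Y,\ (\partial_L+t\mathcal D_\mu)Y\big),\qquad H^2(\Om)\to L^2(\Om)\times H^{1/2}(\Gamma).
\]
The coercive estimate, applied to $Y$ and to its tangential derivatives, shows that it is bounded below uniformly in $t$. Here we use the commutator bound for $\mathcal D_\mu$. At $t=0$ it is a classical Neumann problem, hence invertible. By the method of continuity it is invertible at $t=1$.

Let $X'\in H^1$ solve $Q_{V,\mu}(X',\cdot)+C(X',\cdot)_{L^2}=Q_{V,\mu}(X,\cdot)+C(X,\cdot)_{L^2}$. Testing with those $Y\in H^2$ for which $(\partial_L+\mathcal D_\mu)Y=0$ shows that $X-X'$ is orthogonal to all of $L^2$.
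\end{proof}

The kernel of $Q_V$ is finite dimensional and contains $\kk$. We call $V$ \emph{nondegenerate} if it equals $\kk$.

\section{The construction}

\begin{proposition}\label{design}
If $b$ is small enough, then a positive multiple of any given smooth stack occurs in a rich, stationary, nondegenerate design.
\end{proposition}

Given a design and a large integer $N$, define levels $t_{j,k}$ by
\[
N\int_{-\infty}^{t_{j,k}}w_j=k-\tfrac12 .
\]
The leaves $f_j^{-1}(t_{j,k})$ are the \emph{sheets} $S_\alpha$. Let $S$ be their disjoint union.

\begin{proposition}\label{glue}
Let $V$ be rich, stationary and nondegenerate. For large $N$ there is a compact, properly immersed free boundary minimal surface which contains a graph of height at most $N^{-2/3}$ over the complement in $S$ of disjoint interior disks of radius $N^{-2/3}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
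Take $b\ll\epsilon$, and choose points $y_i$ which are $\epsilon/4$-dense in $\partial M$ and $100b$ apart. Cap off the annuli $C(y_i,15)$ inside $\Om$, join the caps by thin tubes, and push out thin fingers. This gives a connected surface which is $\epsilon/2$-dense in $M$. It is a leaf of a smooth stack whose leaves are all close to it.

Apply Propositions \ref{design} and \ref{glue}. For large $N$ some sheet belongs to this stack. The component of the minimal surface which contains the graph over that sheet satisfies (i) and (ii).
\end{proof}

\section{Existence of nondegenerate stationary designs}

\begin{lemma}\label{closed}
Let $0\le\chi\in C_c^\infty(\Om)$, and let $\rho(x,\nu)>0$ be smooth and even in the unit vector $\nu$. There are smooth designs $W_n$, supported in a fixed compact subset of $\Om$, with
\[
\sum_j m_j\nu_j^{\otimes k}\to\chi\int_{S^2}\rho\,\nu^{\otimes k}\,d\nu\quad\text{in }C^\infty,\qquad k=0,2,4 .
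\]
\end{lemma}

\begin{proof}
By the solution of the Minkowski problem \cite{Nir}, there is a unique smooth, strictly convex, centrally symmetric body $K_y\subset T_yM$ with surface area measure $\rho(y,\cdot)\,d\nu$. It depends smoothly on $y$, by the implicit function theorem on even functions. Fix a bump function $w$ on $(1,2)$ with $\int t^2w\,dt=1$. Consider the stacks
\[
f_y=\varepsilon^{-1}\|\exp_y^{-1}(\cdot)\|_{K_y}\quad\text{with weights}\quad\varepsilon^{-2}\chi(y)w .
\]
Integrate their moments at $x$ over $y$, and substitute $y=\exp_x(\varepsilon v)$. The result is smooth in $(x,\varepsilon)$ up to $\varepsilon=0$, where it has the stated value. Now replace the integral by Riemann sums.
\end{proof}

Let $\mathcal Z$ be the space of fields in $H^{20}_0(\Om)$ which are $L^2$-orthogonal to $\kk$. It contains the force of every design.

\begin{lemma}\label{cone}
If $b$ is small, the forces of smooth designs are dense in $\mathcal Z$.
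\end{lemma}

\begin{proof}
These forces form a convex cone. By the Hahn--Banach theorem it suffices to prove the following. If $Y$ is a distribution on $\Om$, and $\delta W(Y)\ge0$ for all smooth designs $W$ whose force has compact support in $\Om$, then $Y\in\kk$.

\emph{Step 1.} Let $E$ be the symmetric part of $\nabla Y$. By Lemma \ref{closed}, with $\rho$ concentrating, $\operatorname{tr}E-E(e,e)\ge0$ for every local unit field $e$. Hence $E$ is a measure and $|E|\le C\Div Y$. So $Y$ locally has bounded deformation. We use the following facts about such fields \cite{Tem}. They belong to $L^1_{\rm loc}$, and the inclusion in $L^1$ is compact on smooth bounded domains. Uniformly for small $t$,
\begin{equation}\label{BD}
\|Y\|_{L^1(\Gamma_t)}\le C\big(|E|(\Om_t)+\|Y\|_{L^1(\Om_t)}\big).
\end{equation}

\emph{Step 2.} For $b<t<2b$, cut $C(y,\tau)$ at height $t$ and close it with the disk that it bounds in $\Gamma_t$. Average these caps over $(y,\tau,t)$ with a smooth weight $\phi(y)w(\tau)\lambda(t)\ge0$, where $w$ is a fixed bump function and $\lambda\in C_c^\infty(b,2b)$.

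The first variation of a cap consists of the two conormals along its edge and the mean curvature of $\Gamma_t$ on its lid. So the first variation of the average is $\int\lambda(t)\int_{\Gamma_t}\langle Y,G_\phi\rangle\,dt$ for a smooth field $G_\phi$. In the Euclidean model the horizontal components cancel by symmetry, and the vertical component is the flux of the catenoid. After normalizing $w$, we therefore have $G_\phi\to\phi\nabla z$ uniformly on $\{b<z<2b\}$ as $b\to0$.

For fixed $y$ and fixed $t-b\tau/100$ the caps are nested, so rounding their edges gives smooth stacks. As the rounding shrinks, the averaged varifold changes by a density which tends to zero uniformly. Since $E$ is a measure, we may pass to the limit. Thus, for almost every $t\in(b,2b)$,
\begin{equation}\label{cap}
\int_{\Gamma_t}\langle Y,G_\phi\rangle\ge0\qquad\text{for all }\phi\ge0 .
\end{equation}
Equality holds for fields in $\kk$.

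\emph{Step 3.} We claim that, for small $b$, $Y|_{\Om_t}\in\kk$ for almost every $t\in(b,2b)$. This proves the lemma. If the claim fails along a sequence $b\to0$, subtract an element of $\kk$ and rescale so that
\[
\|Y\|_{L^1(\Om_t)}=\operatorname{dist}_{L^1(\Om_t)}(Y,\kk)=1 .
\]
By \eqref{cap} with $\phi=1$,
\[
|E|(\Om_t)\le C\int_{\Om_t}\Div Y=-C\int_{\Gamma_t}\langle Y,\nabla z\rangle\le o(1)\|Y\|_{L^1(\Gamma_t)} .
\]
With \eqref{BD} this gives $|E|(\Om_t)\to0$. So a subsequence converges in $L^1$, together with its traces, to a Killing field $Y_\infty$ on $M$ at distance $1$ from $\kk$. By \eqref{cap}, $\langle Y_\infty,\nabla z\rangle\ge0$ on $\partial M$. Since $\Div Y_\infty=0$, equality holds. Hence $Y_\infty\in\kk$, a contradiction.
\end{proof}

\begin{lemma}\label{adjust}
There are a smooth rich design $V_0$ and a continuous family of rich designs $V_G$, for $G$ in a ball about $0$ in $\mathcal Z$, with $\bH(V_G)=\bH(V_0)+G$. Each $V_G$ is obtained from $V_0$ by changing the functions $f_j$ inside $\Om$ and multiplying the weights by constants.
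\end{lemma}

\begin{proof}
Capped annuli at points of $\Gamma$, small spheres at points of $\Om$, and compactness give a smooth rich design. Replace each $f_j$ by $f_j+\psi_j$, with $\psi_j\in H_0^{22}(\Om)$ small. The force is a smooth function of $\psi$ with values in $\mathcal Z$. Let $\mathcal P$ be its derivative at $0$. Up to a non-zero factor in each row, the principal symbol of $\mathcal P^*$ is
\[
Y\mapsto\Big(m_j\big(\xi\cdot\xi-(\xi\cdot\nu_j)^2\big)\,Y\cdot\nu_j\Big)_j .
\]
By (c) it is injective for every non-zero \emph{complex} $\xi$, at every point of $\overline\Om$.

As in Smith \cite{Smi}, the Nullstellensatz shows that the rows generate all vector-valued homogeneous polynomials of some degree $k$. This is an open condition. So, by a partition of unity,
\[
\nabla^kY=\mathcal Q\,\mathcal P^*Y+\mathcal Q'Y,
\]
with differential operators $\mathcal Q,\mathcal Q'$ of orders $k-2$ and $k-1$. By \eqref{necas},
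\[
\|Y\|_{H^{-20}}\le C\big(\|\mathcal P^*Y\|_{H^{-22}}+\|Y\|_{H^{-21}}\big).
\]
Hence $\mathcal P$ has closed range of finite codimension.

By Lemma \ref{cone}, the forces of finitely many smooth stacks span a complement of this range in $\mathcal Z$. Add these stacks to form $V_0$, and allow their weights to be multiplied by constants near $1$. The force is now a submersion onto $\mathcal Z$ near $V_0$, and so has a continuous local right inverse.
\end{proof}

Given a smooth design $W$, use Lemma \ref{cone} to choose a smooth $W^*$ for which $\bH(W+W^*+V_0)$ is small. For every design $W'$ with force close to that of $W$, the design
\begin{equation}\label{complete}
\widehat{W'}=W'+W^*+V_G,\qquad G=-\bH(W'+W^*+V_0),
\end{equation}
is rich and stationary.

\begin{proof}[Proof of Proposition \ref{design}]
A \emph{homothety} is a field $X$ with $L_Xg$ a constant multiple of $g$. The dimension of the space of homotheties of $\Om_t$ is monotone in $t$, so it is constant for small $t$. Hence, for small $b$, every homothety of $\Om$ extends to $M$. Let $\mathfrak h$ be the space of these fields.

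Among rich stationary designs, choose $V$ with kernel $K$ of least dimension. If $V'$ is another one, then $V+\varepsilon V'$ also has a kernel of least dimension for small $\varepsilon>0$. By \eqref{complete} it therefore suffices to prove $K=\kk$. By Lyapunov--Schmidt reduction, the kernel of $Q_V+\varepsilon Q_{V'}$ is isomorphic to that of a form $\varepsilon Q_{V'}|_K+O(\varepsilon^2)$ on $K$. Hence
\begin{equation}\label{vanish}
Q_{V'}|_K=0\qquad\text{for all rich stationary }V'.
\end{equation}
Let $X\in K$. It is of class $C^3$ in $\Om$ by ellipticity.

\emph{Step 1: $X$ is conformal.} Let $E$ be the symmetric part of $\nabla X$. For a design $W$ supported in $\Om$, the second variation formula expresses $Q_W(X,X)$ as the integral over $W$ of
\[
|(\nabla_PX)^\perp|^2+(\Div_PX)^2-\sum_{i,k}\langle\nabla_{e_i}X,e_k\rangle\langle\nabla_{e_k}X,e_i\rangle
\]
plus terms of degree at most two in $\nu$. Here $P=\nu^\perp$ has orthonormal basis $e_1,e_2$. This is a polynomial in $\nu$ with quartic part $-E(\nu,\nu)^2$.

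Let $\rho_4(x,\cdot)$ be a small smooth family of spherical harmonics of degree four. Apply Lemma \ref{closed} to $\rho=1$ and to $\rho=1+\rho_4$. The forces of the two sequences have the same limit. Complete both by \eqref{complete} with the same $W^*$, apply \eqref{vanish} and subtract. In the limit,
\[
\int\chi\,\rho_4\,E(\nu,\nu)^2=0 .
\]
So $|\nu|^2$ divides the polynomial $E(\nu,\nu)^2$, and hence divides $E(\nu,\nu)$. That is, $E=\lambda g$ for a function $\lambda$.

\emph{Step 2: $X\in\mathfrak h$.} Let $Y$ have compact support in $\Om$. Moving $V$ by $X$ is equivalent to a conformal change of metric. Since $V$ is stationary,
\[
Q_V(X,Y)=\int\big(2\lambda\Div_PY+2Y(\lambda)\big)\,dV=2\int(\nabla\lambda)^\perp\,Y^\perp\,dV .
\]
The normals span, so $\nabla\lambda=0$.

\emph{Step 3: $X^\perp$ satisfies the Robin condition on every annulus.} Homotheties preserve minimality and stationarity. So for $X'\in\mathfrak h$ and any rich stationary $V'$, \eqref{Q} and Green's formula give
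\[
Q_{V'}(X',Y)=\int_\Gamma\langle T_{V'}X',Y\rangle,\qquad T_{V'}=\sum_jw_j(f_j)\,T_{f_j}.
\]
Here $T_fX'$ is a positive multiple of $\nu$ times the conormal derivative on $\Gamma$ of the Jacobi field $P_0X'^\perp-X'^\perp$.

Steps 1 and 2 apply also to $V+\varepsilon V'$. So the kernel of $T_V+\varepsilon T_{V'}$ on $\mathfrak h$ has constant dimension for small $\varepsilon\geq0$, and therefore $T_{V'}X\in T_V(\mathfrak h)$.

Take $V'=\widehat{W'}$, where $W'=(f,w)$ is a smooth stack with $f$ fixed and $w$ small but otherwise arbitrary. By the last assertion of Lemma \ref{adjust}, the fields $w(f)\,T_fX$ all lie in one finite dimensional space. This forces $T_fX=0$. By unique continuation, $X^\perp=P_0X^\perp$ on every annulus $C(y,\tau)$ with $10<\tau<20$, as claimed.

\emph{Step 4.} Let $n=\nabla z$, and take two annuli which are tangent at a point of $\partial M$. We have $\partial_nX^\perp=\langle\nabla_nX,\nu\rangle+\langle X,\nabla_n\nu\rangle$. All terms in their Robin conditions agree except $\langle X,n\rangle\langle\nabla_n\nu,n\rangle$. By minimality, $\langle\nabla_n\nu,n\rangle$ is, up to sign, the geodesic curvature of the boundary curve. We can choose these curvatures to be different, so $\langle X,n\rangle=0$. Then $\int_M\Div X=0$, so $\lambda=0$ and $X\in\kk$.
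\end{proof}

\section{Placing the rivets}

Fix $V$ as in Proposition \ref{glue}. Constants in $\lesssim$ and $O(\cdot)$ depend only on $V$ and $M$, and $o(1)$ refers to $N\to\infty$. Put $\kappa=10^{-3}$, $\beta=10^{-2}$ and
\begin{gather*}
r=N^{-2/3},\qquad R_0=N^{-1/2+\kappa},\qquad R_1=R_0/\log N,\\
\delta=N^{-1/15},\qquad\eta=N^{-1/2+3\kappa},\qquad\theta=\eta R_0^{1-\beta}.
\end{gather*}
Thus $\theta=N^{-0.99101}$. Each of the following holds by a power of $N$:
\begin{equation}\label{exp}
N^{-1}\ll\eta^2\ll\theta,\qquad\delta^{1/5}\theta\ll N^{-1},\qquad(NR_0)^{1/2}\theta\ll\delta r .
\end{equation}

Let $\sigma$ be $1/N$ times the area measure on $S$. The levels satisfy $|N^{-1}\sum_kh(t_{j,k})-\int hw_j|\le N^{-1}\int|h'|$. So, for $\phi$ supported in a ball of radius $R$, on each stack
\begin{equation}\label{disc}
\Big|\int\phi\,d\sigma-\int\phi\,m_j\Big|\lesssim N^{-1}R^2\big(\sup|\phi|+R\sup|\nabla\phi|\big).
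\end{equation}

The \emph{slab} of the sheet at level $t_{j,k}$ is the set
\[
\{t_{j,k}\le f_j<\min(t_{j,k+1},\,t_{j,k}+C_0/N)\}.
\]
Its thickness is comparable to $1/N$. Call the $j$-th stack \emph{heavy} at $x$ if $w_j(f_j(x))>2/C_0$. Its slabs then cover a neighborhood of $x$. By compactness we can fix $C_0$, and a relatively compact, rotation invariant open set $\mathcal G$ of good quadruples, with the following property. At each point of $\overline\Om$ the heavy stacks contain a rich set for which (a) and (b) hold with quadruples in $\mathcal G$.

A \emph{type} $\tau$ is an ordered quadruple of stacks. Let $Z_\tau$ be the set of points $x$ with $z>b+10R_1$ which lie in a slab of each of the four stacks, and at which the four normals $\nu_i$ form a quadruple in $\mathcal G$. Let $\alpha_i(x)$ be the four sheets, and let $a_i(x)$ satisfy $\sum a_i\nu_i=0$ and $\sum a_i^2=1$. Cover $\Om$ by balls $B$ of radius $R_1$ such that the balls $4B$ have bounded overlap.

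\begin{lemma}\label{place}
For large $N$ there is a set of points $p$, called \emph{rivets}, which are $10r$ apart, each with a type $\tau$ such that $p\in Z_\tau$, and with the following properties. In each ball $B$ of the cover, each sheet carries $O(NR_1^2)$ rivets. For each $B$, each $\tau$ and all real numbers $c_\alpha$,
\[
\int_{B\cap Z_\tau}\Big(\sum_ia_ic_{\alpha_i}\Big)^2\lesssim\frac1{N^2}\sum_{p\in B}\Big(\sum_ia_ic_{\alpha_i}\Big)^2+o(1)\frac{R_1^2}{N}\sum_\alpha c_\alpha^2 .
\]
\end{lemma}

\begin{proof}
Partition $M$ into cells of diameter $O(r)$ and volume comparable to $r^3=N^{-2}$. In each cell, independently, toss a coin and choose a point and a type uniformly. Keep the point if it lies in $Z_\tau$, its coin shows heads, and the coins of all other cells within distance $10r$ show tails.

Fix $B$, and let $n\lesssim NR_1$ be the number of slabs meeting it. Assign to each cell the vector $\xi=\sum a_ie_{\alpha_i}\in\R^n$ if it yields a rivet in $B$, and $\xi=0$ otherwise. Put $Z=\sum\xi\xi^T$ and $D=NR_1^2\ge N^\kappa$. The quadratic form $\mathbb EZ$ is at least $cN^2$ times the left side of the inequality. Also $\|\mathbb EZ\|\lesssim D$, since a slab has volume $O(R_1^2/N)$ in $B$.

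The cells split into boundedly many classes, within each of which the $\xi$ are independent. We apply the matrix Bernstein inequality \cite{Tro} to each class. It says that a sum of independent centered symmetric $n\times n$ matrices of norm at most $1$, with variance of norm at most $v$, has norm at least $t$ with probability at most $2n\exp(-t^2/(2v+2t/3))$. Here $v\lesssim D$. So $\|Z-\mathbb EZ\|\lesssim D^{2/3}$ for all $B$ simultaneously, with probability tending to $1$. This gives the inequality. The diagonal of $Z$ gives the count, because the $|a_i|$ are bounded below.
\end{proof}

Let $D_{p,i}$ be the disk of radius $r$ in $S_{\alpha_i(p)}$ centered at the point nearest to $p$, with normal coordinates $y$. Fix a radial cutoff $\chi_0$ on $\R^2$ which is $0$ for $|y|\le1/4$ and $1$ for $|y|\ge1/2$, and put $2\pi\psi=\Delta(\chi_0\log|y|)$. Let $\psi_{p,i}$ be $r^{-2}\psi(y/r)$, normalized to have integral $1$ on $D_{p,i}$. The \emph{strain} of a function $v$ on $S$ at $p$ is
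\[
\ell_p(v)=\sum_ia_i(p)\int\psi_{p,i}\,v .
\]

In two dimensions, the mean of $v^2$ over a disk of radius $2r$ inside a disk of radius $R\le1$ satisfies
\begin{equation}\label{logP}
\operatorname{mean}_{2r}(v-\bar v)^2\lesssim\log N\int_{\text{disk of radius }R}|\nabla v|^2,
\end{equation}
where $\bar v$ is the mean over the larger disk. Take the larger disks to be $S_\alpha\cap4B$ and use the count in Lemma \ref{place}. This gives
\begin{equation}\label{sample}
\frac1{N^2}\sum_{p\in B}\sum_i\operatorname{mean}_{2D_{p,i}}(v^2)\lesssim\int_{4B}\Big(v^2+\frac{R_0^2}{\log N}|\nabla v|^2\Big)\,d\sigma .
\end{equation}

The next lemma says that riveted sheets move as one body. Let $x_N\in\overline\Om$ converge to $x_\infty$, and dilate about $x_N$ by $1/R_0$. Along a subsequence $\Om$ converges to $\Om_\infty$, which is $\R^3$ or a half-space.

\begin{lemma}\label{rigid}
Suppose that for every $L$ the functions $v=v_N$ satisfy
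\begin{gather*}
\int_{B_{LR_0}(x_N)\cap\Om}(v^2+R_0^2|\nabla v|^2)\,d\sigma=O(R_0^3),\\
N^{-2}\sum_{p\in B_{LR_0}(x_N)}\ell_p(v)^2=o(R_0^3).
\end{gather*}
Then a subsequence converges strongly to $X^\perp$ for some $X\in L^2_{\rm loc}(\overline\Om_\infty)$. This means that, for all $L$ and all continuous fields $X'$,
\[
\limsup R_0^{-3}\int_{B_{LR_0}(x_N)\cap\Om}|v-X'^\perp|^2\,d\sigma\lesssim\int_{B_{2L}\cap\Om_\infty}|X-X'|^2 .
\]
\end{lemma}

\begin{proof}
Extend $v$ from the sheets of the $j$-th stack to their slabs, as a function $v_j$ constant along the gradient lines of $f_j$. Apply Lemma \ref{place} with $c_\alpha$ the mean of $v$ over $S_\alpha\cap4B$. By \eqref{logP} and the Poincar\'e inequality, replacing $v$ by $c_\alpha$ on either side costs $o(R_0^3)$ in total. Hence, after dilation,
\begin{equation}\label{relation}
\sum_ia_iv_{j_i}\to0\quad\text{in }L^2_{\rm loc}\text{ on }Z_\tau,\qquad\tau=(j_1,\dots,j_4).
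\end{equation}

Consider the heavy stacks which form the rich set at $x_\infty$. Their functions $v_j$ are defined everywhere in $\Om_\infty$ and are bounded in $L^2_{\rm loc}$, together with their derivatives along the leaves of $f_j$. Let $\bar v_j$ be weak limits.

For two such stacks, $v_jv_k\rightharpoonup\bar v_j\bar v_k$. To see this, use coordinates whose first two are the dilates of $f_j$ and $f_k$. With a uniformly small error we may mollify $v_j$ in the second and third variables, and $v_k$ in the first. Moving the last mollifier from $v_k$ onto $v_j$ costs another small error against a test function. Now $v_j$ is mollified in all variables and converges strongly.

Multiply \eqref{relation}, for a quadruple in the rich set, by $v_{j_1}$. We get $v_{j_1}^2\rightharpoonup\bar v_{j_1}^2$, so the convergence is strong. By (a), there is an $X$ with $\bar v_j=\langle X,\nu_j\rangle$ for all stacks of the rich set. By (b) and \eqref{relation}, $v_j-\langle X,\nu_j\rangle\to0$ on the slabs of every other stack.

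This proves the claim away from $\partial\Om_\infty$. The sheets which come near $\Gamma$ are transversal to it. So the gradient bound gives $\int v^2d\sigma=O(\varepsilon R_0^3)$ on the layer $b<z<b+\varepsilon R_0$, which finishes the proof.
\end{proof}

\section{Reduction to an equation on the sheets}

Let $\|u\|_r$ be the $C^{5,1/2}$ norm with lengths measured in units of $r$, so that it controls $r^k|\nabla^ku|$ for $k\le5$. The following lemma is proved in Appendix B.

\begin{lemma}\label{local}
Let $N$ be large and let $p$ be a rivet. Let $\varphi=(\varphi_i)$ be functions on the circles $\partial D_{p,i}$ with $\|\varphi\|_r\lesssim\delta r$. Let $d_i$ be the small solution of $\M(d_i)=0$ on $D_{p,i}$ with these boundary values.

There are a number $s=O(\delta r)$ and a compact immersed minimal surface $\Sigma_p\subset B_{2r}(p)$ bounded by the graphs of the $\varphi_i$. There are also functions $v_i$ on $D_{p,i}$, with $|\nabla v_i|\le1$, whose graphs agree with $\Sigma_p$ except for sets of area $O(s^2)$ lying over $\{|y|<r/8\}$. Both $s$ and $v_i$ depend continuously on $\varphi$. With $\Lambda=\log(r/|s|)\gtrsim\log N$:
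\begin{itemize}
\item[(i)] $v_i-d_i=s\big(a_i\log(|y|/r)+O(\delta^{1/5})\big)$ for $r/4\le|y|\le r/2$, with six derivatives in units of $r$;
\item[(ii)] $\sum_ia_i\operatorname{mean}(\varphi_i)=(1+o(1))\Lambda s+O(\delta\|\varphi\|_r+N^{-1})$;
\item[(iii)] $\int\big(r^{-2}|v_i-d_i|^2+|\nabla(v_i-d_i)|^2\big)\lesssim\Lambda s^2$.
\end{itemize}
\end{lemma}

Expressions such as $\Lambda s$ are zero when $s=0$.

Given $u$ on $S$ with $\|u\|_r\le\delta r$, apply the lemma at each rivet to the boundary values of $u$. This defines $s_p$ and $\Lambda_p$. On $D_{p,i}$ put
\[
\tilde u=d_i+\chi_0(y/r)(v_i-d_i),\qquad F(u)=\M(\tilde u),
\]
and put $F(u)=0$ elsewhere. By (i), $F(u)$ is supported in the annuli $r/4\le|y|\le r/2$, and
\begin{equation}\label{F}
F(u)=-s_p\big(2\pi a_i\psi_{p,i}+O(\delta^{1/5}r^{-2})\big)
\end{equation}
with four derivatives in units of $r$. By interior regularity it is bounded in $C^5$, and it is continuous in $u$.

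Suppose that $\M(u)=F(u)$ on all the disks. Then $u=\tilde u$ there, by uniqueness for the Dirichlet problem on a small disk. So $u=v_i$ near each circle, and the graph of $u$ outside the disks fits together with the $\Sigma_p$. This gives a properly immersed surface $\Sigma(u)$, orthogonal to $\partial M$. It is minimal if $\M(u)=F(u)$ everywhere.

\subsection{The homotopy}

Replace $M$ and $V$ by two disjoint copies of themselves. A solution on the double gives one on $M$. Put $(X,Y)=\int_\Om X^\perp Y^\perp dV$. Fix $0\le\chi\in C_c^\infty(\Om)$ which does not vanish identically on either copy, and a basis $Z_k$ of $\kk$. Let
\[
B_0(X,Y)=\sum_k(X,\chi Z_k)(Y,\chi Z_k).
\]
Testing with $\kk$ shows that $Q_V+B_0$ is nondegenerate.

This form has finitely many negative eigenvalues with respect to $(\cdot,\cdot)$. Because there are two copies, each eigenspace carries an orthogonal complex structure. Multiplying the operator by $e^{i\pi t}$ on the negative eigenspaces gives a path of nondegenerate finite rank perturbations which ends at a positive form. Approximate the eigenfields in $L^2$ by fields in $C_c^\infty(\Om)$. We obtain a continuous path, starting at $B_0$,
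\[
B_t(X,Y)=\sum_{k,l}b_{kl}(t)(X,W_k)(Y,W_l),\qquad W_k\in C_c^\infty(\Om),
\]
such that $Q_V+B_t$ is nondegenerate for $0\le t\le1$ and $Q_V+B_1$ is positive. Define
\[
K_tu=\sum_{k,l}b_{kl}(t)\Big(\int uW_k^\perp\,d\sigma\Big)W_l^\perp .
\]

Let $\omega$ be a cutoff at scale $r$ which is $0$ on the disks $2D_{p,i}$ and $1$ outside the disks $3D_{p,i}$. In each ball of radius $R_0$ the set $\{\omega\ne1\}$ has measure $O(N^{-1/3}R_0^3)$. We consider the equations
\begin{equation}\tag{I}
\M(u)-F(u)+\omega(\mu u+K_tu)=0,
\end{equation}
where $(t,\mu)$ runs along straight segments from $(0,0)$ to $(1,0)$ to $(1,R_0^{-2})$. They are followed by
\begin{equation}\tag{II}
t\big(\M(u)-F(u)+\omega(\mu u+K_1u)\big)+(1-t)(J+\mu)u=0,
\end{equation}
where $\mu=R_0^{-2}$ and $t$ runs from $1$ to $0$.

For a ball $B$ of radius $R$, put
\[
\|v\|_B^2=R^{-3}\int_Bv^2\,d\sigma,\qquad\mathcal E(B)=\|\nabla u\|_B^2+\frac1{NR^3}\sum_{p\in B}\Lambda_ps_p^2 .
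\]
Fix a small $R_*>0$, and extend vectors $c\in T_xM$ by radial parallel transport. For $x\in\overline\Om$ and $R_0\le R\le R_*$ define
\begin{gather*}
\osc(x,R)=\min_c\|(u-c^\perp)1_\Om\|_{B_R(x)},\\
[u]=\|u1_\Om\|_{L^2(\sigma)}+\sup_{x,R}R^{-\beta}\osc(x,R).
\end{gather*}
For a constant $A\geq1$, let $\mathcal O$ be the set of $u\in C^{5,1/2}(S)$ satisfying the Robin condition and
\begin{equation}\label{O}
\|u\|_r<\delta r,\qquad\sup_{x\in M}\mathcal E(B_{R_0}(x))<A^2\eta^2,\qquad[u]<\theta .
\end{equation}
It is bounded and open. It contains $0$, because then $s_p=O(1/N)$ by Lemma \ref{local}(ii).

\begin{proposition}\label{apriori}
There is an $A$ such that, for large $N$, no solution of \textup{(I)} or \textup{(II)} lies on $\partial\mathcal O$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{glue}]
Each equation has the form $-a^{kl}(u)\nabla^2_{kl}u=h(u)$, with $a(u)$ and $h(u)$ in $C^{4,1/2}$. Adding a large multiple of $u$ to both sides and inverting the left side with frozen coefficients turns it into a fixed point problem for a compact map. At the end of (II) the problem is linear and invertible, so its Leray--Schauder degree on $\mathcal O$ is $\pm1$. By Proposition \ref{apriori}, (I) has a solution $u\in\mathcal O$ for $t=\mu=0$.

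Here $K_0u=\chi Z^\perp$ for some $Z\in\kk$. The first variation of $\Sigma(u)$ along $Z$ vanishes. By \eqref{fv},
\[
\int\omega\chi Z^\perp\big(Z^\perp+O(\delta\|Z\|)\big)\,d\sigma=0 .
\]
The normals span and $\kk$ is finite dimensional, so $Z=0$. Hence $\Sigma(u)$ is a free boundary minimal surface. It is smooth by elliptic regularity.
\end{proof}

\section{The a priori estimate}

We prove Proposition \ref{apriori}. Let $u\in\overline{\mathcal O}$ solve (I) or (II). We show that the three inequalities \eqref{O} are strict. Constants are independent of $A$, but terms $o(1)$ may depend on $A$. In this section a \emph{small ball} is one of radius $R_0$.

By \eqref{disc} and richness, $\|c^\perp1_\Om\|_{B_R(x)}$ is comparable to $|c|$. Comparing the minimizers $c$ on nested balls, as in Campanato's theorem, and interpolating those of the small balls, we get a field $X$ on $\overline\Om$ with
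\begin{equation}\label{X}
\|X\|_{C^\beta}\lesssim\theta,\qquad\|(u-X^\perp)1_\Om\|_B\lesssim\theta R_0^\beta=\eta R_0
\end{equation}
for all small balls $B$.

\subsection{Estimates at the rivets}

Let $\|u\|_p$ be the sum of the norms $\|u\|_r$ on the four disks $D_{p,i}$, and put $\varepsilon_p=\delta^{1/5}\|u\|_p+N^{-1}$. Since $\mu r^2\le\delta$, Schauder estimates give
\[
\|u\|_p\lesssim\sum_i\big(\operatorname{mean}_{2D_{p,i}}u^2\big)^{1/2}+|s_p|+r^2 .
\]
By \eqref{sample}, \eqref{X} and \eqref{exp}, on each small ball
\begin{equation}\label{eps}
\sum_{p\in B}\varepsilon_p^2\lesssim R_0^3,\qquad\frac1N\sum_{p\in B}|s_p|\varepsilon_p\lesssim A\eta^2N^{-3\kappa}R_0^3 .
\end{equation}
On $D_{p,i}$, the function $u$ differs from the harmonic function with the same boundary values by $O(|s_p|+\delta\|u\|_p+r^2)$. As $\psi$ is radial, Lemma \ref{local}(ii) gives
\begin{equation}\label{spring}
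\ell_p(u)=(1+o(1))\Lambda_ps_p+O(\varepsilon_p).
\end{equation}

Let $c=O(\theta)$ be a vector, and let $\zeta$ be a function with $|\nabla\zeta|\lesssim1/R_0$. We have $\ell_p(c^\perp)=O(r\theta)$, because $\sum a_i\nu_i=0$. So \eqref{F} and \eqref{spring} give, on the four disks of a rivet,
\begin{equation}\label{work}
-\int F(u)\,\zeta^2(u-c^\perp)\ge\zeta(p)^2\Lambda_ps_p^2-C|s_p|\varepsilon_p\,\sup_{B_{2r}(p)}\big(\zeta^2+R_0|\nabla\zeta^2|\big).
\end{equation}

The first inequality in \eqref{O} follows from an $L^2$ bound. Suppose that
\begin{equation}\label{L2}
\|u\|_B\lesssim A\theta\qquad\text{for all small balls }B\subset M.
\end{equation}
Restrict \eqref{L2} and the energy bound to a single sheet and use \eqref{logP}. The mean of $u^2$ over any disk of radius $2r$ is then $O(A^2NR_0\theta^2)$, and $s_p^2$ obeys the same bound. Schauder estimates at scale $r$ and \eqref{exp} give $\|u\|_r=o(\delta r)$.

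\subsection{Equation (II)}

Test with $\zeta^2u$, where $\zeta=\exp(-\varepsilon\operatorname{dist}(x,\cdot)/R_0)$ and $\varepsilon$ is a small constant. Use \eqref{weak}, \eqref{work} with $c=0$, and \eqref{eps}. The Poincar\'e inequality on the disks $3D_{p,i}$ lets us replace $\omega$ by $1$ in the term $\mu\omega u^2$. That term absorbs the derivatives of $\zeta$ and the lower order terms. The sources $H$ and $K_1u$ are bounded and contribute $O(R_0^2)$. So on each small ball
\[
\|\nabla u\|_B^2+R_0^{-2}\|u\|_B^2\lesssim A\eta^2N^{-3\kappa}.
\]
Thus $\|u\|_B=o(\theta R_0^\beta)$, which gives $[u]=o(\theta)$ and \eqref{L2}. By \eqref{spring} and \eqref{sample}, the rivets contribute $O(NR_0^2\cdot A\eta^2N^{-3\kappa})=o(\eta^2)$ to $\mathcal E(B)$. This settles (II). From now on $u$ solves (I).

\subsection{The first variation}

Let $R_0\le R\le R_*$. Let $Y$ be supported in a ball of radius $R$, vanish near $\partial M$, and satisfy $|\nabla^kY|\lesssim R^{-k}$ for $k\le3$.

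\begin{lemma}\label{macro}
If $Y$ is supported in $\Om$, or if \eqref{L2} holds, then
\begin{equation}\label{identity}
\int\big(u\,\cL Y+\omega(\mu u+K_tu)Y^\perp\big)\,d\sigma=o\big(\theta R^{1+\beta}(1+\mu R^2)\big).
\end{equation}
Moreover, for a vector $c=O(\theta)$ at the center of the ball,
\begin{equation}\label{const}
\int c^\perp\cL Y\,d\sigma=O(\theta R^3+\theta/N).
\end{equation}
\end{lemma}

\begin{proof}
Since $\omega=0$ on the disks, $\Sigma(u)$ is defined. We compute $N^{-1}\delta\Sigma(u)(Y)$ in two ways. By \eqref{fv} and (I) it equals
\[
-\int\omega(\mu u+K_tu)Y^\perp\,d\sigma+O\big(A^2(1+\mu)\theta(\theta/R+\eta)R^3\big).
\]

On the other hand, let $\hat u$ equal $v_i$ on the disks and $u$ elsewhere. By Lemma \ref{local}(iii), on small balls $\|\nabla\hat u\|_B\lesssim A\eta$ and $\|\hat u-u\|_B\lesssim Ar\eta$. The surface $\Sigma(u)$ is the graph of $\hat u$ up to sets of area $O(s_p^2)$ at the rivets. Expand the integral of $\Div Y$ over this graph to second order in $(\hat u,\nabla\hat u)$. The term of order zero is $\int HY^\perp d\sigma$, which is $O(R^2/N)$ by \eqref{disc}, because $V$ is stationary. Hence
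\[
N^{-1}\delta\Sigma(u)(Y)=\int u\,\cL Y\,d\sigma+O\big(R^2/N+A^2(r\eta R+\eta^2R^2+\theta\eta R+\theta^2)\big).
\]
By \eqref{exp} and $R\ge R_0$, all the errors have the required size.

For \eqref{const}, use \eqref{disc} to replace $\sigma$ by $V$. Integration by parts then moves both derivatives from $Y$ onto the smooth field $c$.
\end{proof}

As a first consequence,
\begin{equation}\label{sup}
\sup|X|\lesssim\theta(1+\mu)^{-\beta/2}.
\end{equation}
This needs proof only when $R=\mu^{-1/2}$ is small. Every point of $\overline\Om$ is within $O(R)$ of a ball $B_R(x)\subset\Om$. Put $c=X(x)$, and take $Y$ to be a cutoff times $c/|c|$. By \eqref{X}, \eqref{identity} and \eqref{const}, $\mu|c|R^3\lesssim\theta R^{1+\beta}$. The H\"older bound then gives \eqref{sup}.

\subsection{The collar}

On the outer part of the $j$-th stack, put $U_j=P_\mu X^\perp$.

\begin{lemma}\label{collar}
The functions $U_j$ satisfy \eqref{sup}, and $\|U_j\|_{C^\beta}\lesssim\theta$ in all three variables. On the outer parts,
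\[
|u-P_\mu u|\le N^{-1.1},\qquad\|(u-U_j)1_{M\setminus\Om}\|_B\lesssim A^{1/2}\eta R_0
\]
for all small balls $B$. In particular \eqref{L2} holds.
\end{lemma}

\begin{proof}
The first bound is the maximum principle. Along a leaf, \eqref{X}, \eqref{sup} and the usual barriers give the H\"older bound and $|\nabla^2U_j|\lesssim\theta d^{\beta-2}$. The difference of the functions on two leaves at distance $h$ has boundary values $O(\theta h^\beta)$, and solves the equation with right side $O(h\theta d^{\beta-2})$. So it is $O(\theta h^\beta)$.

On an outer part, $\M(u)+\mu u=0$. Put $m=\delta r$. There is no rivet within distance $9R_1$, so interior estimates give
\[
|\nabla^ku|\lesssim m(d+R_1)^{-k},\qquad k=1,2 .
\]
For $d>\mu^{-1/2}$ one applies them at scale $\mu^{-1/2}$ and uses the exponential decay of $u$ given by the maximum principle. By \eqref{quad},
\[
|(J+\mu)u|\lesssim m^2(d+R_1)^{-2}+m^3(d+R_1)^{-4}.
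\]
The Green's function, integrated over the circle at distance $d$ from $\Gamma$, is $O(d)$. Hence $|u-P_\mu u|\lesssim m^2\log N+m^3R_1^{-2}$, which is less than $N^{-1.1}$ for large $N$.

It remains to estimate $P_\mu h$, where $h=u-X^\perp$ on $\Gamma$. The sheets of one stack which meet $B$ have their levels in an interval of length $O(R_0)$. Cut their circles on $\Gamma$ into corresponding arcs of length $R_0$. By the trace inequality, \eqref{X} and the energy bound, for each arc
\[
\frac1N\sum_\alpha\int_{\rm arc}h^2\lesssim R_0^{-1}\cdot R_0^3(\eta R_0)^2+R_0^3(\eta R_0)(A\eta)\lesssim A\eta^2R_0^4 .
\]
By Jensen's inequality $(P_\mu h)^2\lesssim P_0(h^2)$. Integrate the bound for the Poisson kernel over a disk of radius $R_0$, take its supremum over each arc, and sum over the arcs. The result is $O(R_0)$. Therefore $\int_B(P_\mu h)^2d\sigma\lesssim A\eta^2R_0^5$.
\end{proof}

\subsection{The energy}

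Let $B$ be a small ball, and let $\zeta$ be a cutoff for $B$ in $2B$. If $2B$ meets $\Om$, put $\bar c=c^\perp$, where $c$ is a nearby value of $X$. Otherwise $2B$ contains no rivet, and on the $j$-th stack we let $\bar c$ be a nearby value of $U_j$. By \eqref{X}, \eqref{sup} and Lemma \ref{collar},
\[
\|u-\bar c\|_{2B}\lesssim A^{1/2}\eta R_0,\qquad\mu|\bar c|\lesssim\theta R_0^{\beta-2}=\eta/R_0 .
\]
Test (I) with $\zeta^2(u-\bar c)$, and use \eqref{weak}, \eqref{work} and \eqref{eps}. We obtain
\[
\mathcal E(B)\lesssim R_0^{-2}\|u-\bar c\|_{2B}^2+(1+\mu\sup|\bar c|)\|u-\bar c\|_{2B}+o(\eta^2)\lesssim A\eta^2 .
\]
We now fix $A$ so large that this gives $\mathcal E(B)\le\frac12A^2\eta^2$. Constants may depend on $A$ from here on. Only the inequality $[u]<\theta$ remains.

\subsection{A Liouville theorem}

Let $\nu_j$ be finitely many unit vectors containing a rich set, and let $m_j>0$. Let $\Delta_j$ be the Laplacian along the planes orthogonal to $\nu_j$. Let $\Om_\infty$ be $\R^3$, or a half-space whose boundary is transversal to all these planes.

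\begin{lemma}\label{liouville}
Let $0\le\mu<\infty$. Let $U_j$ be functions on $\R^3$ whose $L^2$ norm on $B_1(x)$ is $O((1+|x|)^\beta)$. Suppose that
\begin{itemize}
\item[(i)] $U_j=\langle X,\nu_j\rangle$ in $\Om_\infty$, and $(\mu-\Delta_j)U_j=0$ outside $\overline\Om_\infty$;
\item[(ii)] each $U_j$ is continuous, or has its derivatives along the planes in $L^2_{\rm loc}$;
\item[(iii)] $\sum_jm_j\,(\mu-\Delta_j)U_j\,\nu_j=0$ as a distribution on $\R^3$.
\end{itemize}
Then $X$ is constant.
\end{lemma}

\begin{proof}
In $\Om_\infty$, the field $X$ solves a strongly elliptic system with constant coefficients. If $\Om_\infty=\R^3$, its Fourier transform is supported at the origin. So $X$ is a polynomial, and it is constant because $\beta<1$.

Let $\Om_\infty=\{x_3>0\}$. We may mollify in $x'=(x_1,x_2)$. All the equations can be solved for the second derivative in $x_3$. So $X$ and the $U_j$ are then smooth up to the interface from either side, and they are $O((1+|x|)^\beta)$. By (ii) the $U_j$ are continuous. Let $h=X(\cdot,0)$.

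Fix a frequency $\xi_0\neq0$, or any $\xi_0$ if $\mu>0$. Convolve in $x'$ with a Schwartz function whose Fourier transform is supported near $\xi_0$. By the growth bound, $X$ is now the solution of the Dirichlet problem made of decaying modes, and $U_j$ is the Poisson integral of $\langle h,\nu_j\rangle$ on each outer half-plane. The jump condition in (iii) reads $D(\xi)\hat h=0$, where
\[
D(\xi)=D_0(\xi)+\sum_jc_j\big((\xi\cdot\tau_j)^2+\mu\big)^{1/2}\,\nu_j\otimes\nu_j .
\]
Here $c_j>0$, and $\tau_j$ is the unit vector along the lines in which the $j$-th planes meet the interface. The matrix $D_0(\xi)$ is smooth, and it gives the energy $\int_0^\infty\sum m_j(|\nabla U_j|^2+\mu|U_j|^2)\,dx_3$ of the decaying mode, with gradients taken along the planes. It is positive definite, since a field whose gradient is a scalar matrix is affine. So $D(\xi_0)$ is invertible.

The symbol $D$ need not be smooth. However, after multiplication by a cutoff near $\xi_0$, its entries are Fourier transforms of functions in $L^1((1+|x'|)^\beta dx')$. Indeed, the kernel of $|\xi\cdot\tau_j|$ times a cutoff decays quadratically along $\tau_j$ and rapidly across it, and $\beta<1$. Wiener's lemma holds in this weighted algebra \cite{RS}: an element which does not vanish at $\xi_0$ is invertible near $\xi_0$. Since $h=O((1+|x'|)^\beta)$, it follows that $\hat h=0$ near $\xi_0$.

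If $\mu>0$ we get $X=0$. If $\mu=0$, the Fourier transform of $X$ in $x'$ is supported at the origin, so $X$ depends only on $x_3$. It is then affine, and hence constant.
\end{proof}

\subsection{The oscillation}

Suppose that $[u]=\theta$ for a sequence of solutions with $N\to\infty$. We pass to subsequences freely, and assume that $t$ converges and that $\mu$ converges in $[0,\infty]$.

\emph{Case 1: $\|u1_\Om\|_{L^2(\sigma)}\ge c\theta$ for some $c>0$.} By \eqref{X}, $X/\theta$ converges uniformly to a field $X_\infty\ne0$. By \eqref{sup}, $\mu$ stays bounded. By Lemma \ref{collar} we can pass to the limit in \eqref{identity} with $R$ fixed. This gives
\[
Q_{V,\mu}(X_\infty,\cdot)+B_t(X_\infty,\cdot)=0
\]
in the sense of \eqref{Q}. By Lemma \ref{form}(ii), $X_\infty\in H^1$. Either $\mu=0$ and $Q_V+B_t$ is nondegenerate, or $t=1$ and $Q_{V,\mu}+B_1\ge Q_V+B_1>0$. In both cases $X_\infty=0$, a contradiction.

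\emph{Case 2: $\|u1_\Om\|_{L^2(\sigma)}=o(\theta)$.} Then there are $x=x_N\in\overline\Om$ and $R=R_N\to0$ with
\begin{equation}\label{big}
\osc(x,R)\ge\tfrac12\theta R^\beta .
\end{equation}
Let $\mu R^2\to\mu'\in[0,\infty]$. Put $c=X(x)$ if $\mu'=0$, and $c=0$ otherwise. Dilate by $1/R$ about $x$ and set
\[
v=\frac{u-c^\perp}{\theta R^\beta}.
\]
By \eqref{X}, \eqref{sup} and Lemma \ref{collar}, these functions obey the growth bound of Lemma \ref{liouville} on both sides of $\Gamma$. Let $U_j$ now denote their weak limits, on the stacks of positive density at the limit point.

We claim that in $\Om$ the functions $v$ converge strongly to $X_\infty^\perp$ for some field $X_\infty$, and that hypothesis (ii) of Lemma \ref{liouville} holds. If $R/R_0\to\infty$, this follows from \eqref{X}, Lemma \ref{collar} and the Arzel\`a--Ascoli theorem. If $R/R_0$ is bounded, the energy bound controls the gradient of the dilated functions along the sheets, which gives (ii). By \eqref{spring} and \eqref{eps}, on small balls
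\[
N^{-2}\sum_{p\in B}\ell_p(u-c^\perp)^2\lesssim\Big(\frac{\eta^2\log N}{N}+\frac1{N^2}\Big)R_0^3=o(\eta^2R_0^2)\,R_0^3 .
\]
So Lemma \ref{rigid} applies to $v$, and the claim follows.

Now divide \eqref{identity} by $\theta R^{1+\beta}(1+\mu R^2)$. The term with $K_t$ and the term \eqref{const} tend to zero. When $\mu'=0$, so does the term with $\mu c^\perp$, since by \eqref{sup}
\[
\mu|c|R^3\lesssim\theta R^{1+\beta}(\mu R^2)^{1-\beta/2}.
\]
If $\mu'=\infty$, the limit says that $\sum m_j\langle X_\infty,\nu_j\rangle\nu_j=0$, so $X_\infty=0$. If $\mu'<\infty$, the limit is hypothesis (iii) of Lemma \ref{liouville} with $\mu'$ in place of $\mu$. The outer equation in hypothesis (i) follows from $|u-P_\mu u|\le N^{-1.1}=o(\theta R^\beta)$. So $X_\infty$ is constant in all cases.

By strong convergence, $\osc(x,R)=o(\theta R^\beta)$. This contradicts \eqref{big}, and Proposition \ref{apriori} is proved. \qed

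\appendix

\section{Proof of Proposition \ref{noids}}

Existence of $n$-noids with generic flux is due to Kato, Umehara and Yamada \cite{KUY}. We also need nondegeneracy, so we give the argument.

Fix distinct $p_1,p_2,p_3\in\mathbb C$. Consider the $\mathbb C^3$-valued forms
\[
\Phi=\sum_{i=1}^4\Big(\frac{A_i}{(\zeta-p_i)^2}+\frac{F_i}{\zeta-p_i}\Big)d\zeta,
\]
where $\sum F_i=0$, $F_i\cdot F_i\ne0$, $A_i\ne0$ and $A_i\cdot A_i=A_i\cdot F_i=0$. For fixed $F$, the data $(A,p_4)$ range over a complex manifold of dimension $5$. The quadratic differential $\Phi\cdot\Phi$ has at most double poles at the $p_i$, so it lies in a space of dimension $5$.

Suppose that $\Phi\cdot\Phi=0$, that $\Phi$ has no zeros, and that $F_i=-a_i\nu_i$ is real. Then $\mathbf x=\operatorname{Re}\int\Phi$ is a complete minimal immersion with the required ends. Call a solution without zeros \emph{regular} if the linearization of $\Phi\cdot\Phi$ in $(A,p_4)$ is invertible.

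We claim that, for real $F$, a solution is regular exactly when its bounded Jacobi fields are translations. Up to constants, the kernel of the linearization consists of the harmonic fields $\dot{\mathbf x}$ with $\partial\dot{\mathbf x}\cdot\partial\mathbf x=0$ and
\[
\dot{\mathbf x}=2\operatorname{Re}(\xi_i\,\partial\mathbf x)+O(1)\quad\text{near }p_i ,
\]
where $\xi_i$ is affine in $\zeta$ and vanishes at $p_i$ for $i\le3$. Write $\dot{\mathbf x}=u\,\mathbf n+2\operatorname{Re}(\xi\,\partial\mathbf x)$, with $\mathbf n$ the unit normal. The two equations say that $u$ is a Jacobi field and that $\bar\partial\xi=u\gamma$. Here $\gamma$ is a constant multiple of the conjugate Hopf differential divided by the metric, so $\gamma=O(|\zeta-p_i|^2)$. The asymptotic condition makes $u$ bounded. Conversely, for each bounded Jacobi field $u$ there is a unique vector field $\xi$ on the sphere with $\bar\partial\xi=u\gamma$ which vanishes at $p_1,p_2,p_3$. The resulting $\dot{\mathbf x}$ has the stated form. Constant fields correspond to translations, and the claim follows.

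The Jorge--Meeks $4$-noid \cite{JM} has Gauss map $\zeta^3$, whose nullity is three \cite{MR}. So it is regular. The regular solutions, with $F$ allowed to be complex, form a constructible algebraic set. By the implicit function theorem its projection to the space $\mathbb C^9$ of fluxes has interior points. By Chevalley's theorem the projection contains a non-empty Zariski open set, and hence a dense set of real fluxes.

The real fluxes of regular solutions form an open set, locally carrying smooth families, again by the implicit function theorem. This set is invariant under rotations, permutations and multiplication by non-zero real numbers. Passing to the directions of the $F_i$ proves the proposition. \qed

\section{Proof of Lemma \ref{local}}

Dilate so that $r=1$. The metric, the four sheets and the graphs $\Delta_i$ of the $d_i$ are then $O(\delta)$-close to the Euclidean metric and to four planes through the origin $p$. The closure of $\mathcal G$ is compact, so finitely many smooth families $\mathcal N$ serve for all rivets.

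\emph{Step 1: choice of position and size.} For $q$ near $p$, let $h_i(q)$ be the signed distance from $\Delta_i$. Let $\mathcal N_q\subset T_qM$ be the $4$-noid with normals $\nabla h_i(q)$, and let $a_i(q)$, $c_i(q)$ be its constants. Let $\varrho_i$ be the distance in $\Delta_i$ from the point nearest to $q$. Let
\[
G_i=\log\varrho_i+\gamma_i(q)+O(\varrho_i)
\]
be the Dirichlet Green's function of the Jacobi operator of $\Delta_i$.

For $s\ne0$ of either sign, the $i$-th end of $\exp_q(s\mathcal N_q)$ has height approximately $h_i(q)+s(a_i(q)\log(\varrho_i/|s|)+c_i(q))$ over $\Delta_i$. This matches $sa_i(q)G_i$ when
\begin{equation}\label{match}
h_i(q)=a_i(q)\,s\log|s|+\big(a_i(q)\gamma_i(q)-c_i(q)\big)s,\qquad i=1,\dots,4 .
\end{equation}
Use $\varsigma=s\log|s|$ as an unknown. Then $s$ is a Lipschitz function of $\varsigma$ with small constant. The linear map $(q,\varsigma)\mapsto(\langle q,\nu_i\rangle-a_i\varsigma)_i$ is invertible, because $(a_i)$ is orthogonal to all $(\langle q,\nu_i\rangle)_i$. By the contraction principle, \eqref{match} has a unique small solution. It is continuous in $\varphi$, and
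\[
|q|+|\varsigma|\lesssim\|\varphi\|+(Nr)^{-1}\lesssim\delta .
\]
We also have
\[
h_i(q)=\langle q,\nu_i\rangle-\operatorname{mean}(\varphi_i)+O\big(\delta\|\varphi\|+(Nr)^{-1}\big).
\]
Multiplying \eqref{match} by $a_i$ and summing gives (ii). If $s=0$, we let $\Sigma_p$ be the disjoint union of the $\Delta_i$, and $v_i=d_i$.

\emph{Step 2: the approximate solution.} Let $s\ne0$, and put $T=\log(1/|s|)$. Let $\Sigma_0$ be $\exp_q(s\mathcal N_q)$ within distance $|s|^{2/3}$ of $q$, and the normal graphs of $sa_i(q)G_i$ over $\Delta_i$ beyond twice that distance. Interpolate in between. Let $\varrho$ be a smooth weight, comparable to $|s|$ on the core and equal to $\varrho_i$ on the ends. Let $\|\cdot\|_k$ be the supremum of the scale invariant $C^{k,1/2}$ norms on balls of radius comparable to $\varrho$.

On the inner part, the curvature of $M$ gives $\varrho^2H=O(\varrho^3)$. On the outer part only quadratic terms remain, and $\varrho^2H=O(s^2T^2/\varrho)$. On the overlap, by \eqref{match}, the two graphs differ by $O(\varrho^2+s^2/\varrho+|s|T\varrho)$. Hence
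\[
\|\varrho^2H\|_0\le|s|^{5/4}.
\]

\emph{Step 3: the linear estimate.} Let $\mathcal J$ be the Jacobi operator of $\Sigma_0$. We claim that, for large $N$ and $\xi=0$ on $\partial\Sigma_0$,
\begin{equation}\label{lin}
\|\xi\|_2\lesssim T^3\|\varrho^2\mathcal J\xi\|_0 .
\end{equation}
By Schauder estimates it suffices to bound $\sup|\xi|$. Suppose that along a sequence $\sup|\xi|=1$ and $\|\varrho^2\mathcal J\xi\|_0\le T^{-3}$.

On each disk, $\xi$ converges to a bounded harmonic function on the punctured disk with zero boundary values, hence to $0$. On the core, dilated by $1/s$, it converges to a bounded Jacobi field, hence to $\langle e,\mathbf n\rangle$ for some $e\in\R^3$. Let $\mathbf n_i=\pm\nu_i$ be the limits of $\mathbf n$ at the ends.

On each neck $K|s|\le\varrho\le1/K$, use coordinates $t=\log\varrho$ and an angle $\vartheta$. Then
\begin{equation}\label{neck}
|(\partial_t^2+\partial_\vartheta^2)\xi|\lesssim T^{-3}+|s|/\varrho+\varrho .
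\end{equation}
Let $b_i$ be the $t$-derivative of the circular mean of $\xi$ at $\varrho=|s|^{3/4}$. By \eqref{neck}, this derivative equals $b_i+O(T^{-2}+|s|/\varrho+\varrho)$ along the whole neck. Integrating, and then letting $K\to\infty$, we get $Tb_i\to-\langle e,\mathbf n_i\rangle$.

Apply Green's formula to $\xi$ and the translation field $\langle e,\mathbf n\rangle$ on the region $\{\varrho\le|s|^{3/4}\}$. It gives $\sum_i(\langle e,\mathbf n_i\rangle+o(1))\,b_i=O(T^{-2})$. Hence $\sum\langle e,\mathbf n_i\rangle^2=0$, and $e=0$.

So $\xi\to0$ on the core and on the disks. By \eqref{neck} and the maximum principle, $|\xi|\le o(1)+C/K$ on the necks. This contradicts $\sup|\xi|=1$ and proves \eqref{lin}. The Dirichlet problem has index zero, so $\mathcal J$ is invertible.

\emph{Step 4: the correction.} The nonlinear part of $\varrho^2H$ for the normal graph of $\xi$ is $O(|s|^{-1}\|\xi\|_2^2)$, with the corresponding Lipschitz bound. By \eqref{lin} and the contraction principle there is a unique $\xi$, with $\|\xi\|_2\le|s|^{6/5}$ and zero boundary values, whose graph $\Sigma_p$ is minimal. It depends continuously on $\varphi$ where $s\neq0$.

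For a large constant $K$, the part of $\Sigma_p$ where $\varrho\ge K|s|$ consists of four graphs $v_i$ over the sheets. The rest has area $O(s^2)$. Extend $v_i$ across the hole with gradient at most $1$. Then
\[
|v_i-d_i|\lesssim|s|(1+|\log\varrho|),\qquad|\nabla(v_i-d_i)|\lesssim|s|/\varrho,
\]
where $\varrho$ is taken to be $|s|$ in the hole. This gives (iii), and continuity at $s=0$.

For $|y|\ge1/8$ we have $v_i-d_i=s\big(a_i\log|y|+O(\delta)+O(|s|^{1/5})\big)$. The difference $v_i-d_i$ solves a linear elliptic equation whose coefficients are $O(\delta)$-close to those of the Laplacian. Interior estimates then give (i). \qed

\begin{thebibliography}{99}

\bibitem{AL} M. Avellaneda and F.-H. Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. \textbf{40} (1987).

\bibitem{BLPS} C. Bellettini, M. Li, D. Parise and L. Sarnataro, \emph{Regularity and compactness theory of stable free-boundary minimal hypersurfaces}, arXiv:2610.09596.

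\bibitem{Bos} W. Bos, \emph{Kritische Sehnen auf Riemannschen Elementarraumst\"ucken}, Math. Ann. \textbf{151} (1963).

\bibitem{CS} J. Corvino and R. Schoen, \emph{On the asymptotics for the vacuum Einstein constraint equations}, J. Differential Geom. \textbf{73} (2006).

\bibitem{CR} C. Cos\'in and A. Ros, \emph{A Plateau problem at infinity for properly immersed minimal surfaces with finite total curvature}, Indiana Univ. Math. J. \textbf{50} (2001).

\bibitem{Cou} R. Courant, \emph{The existence of minimal surfaces of given topological structure under prescribed boundary conditions}, Acta Math. \textbf{72} (1940).

\bibitem{Fra} A. Fraser, \emph{On the free boundary variational problem for minimal disks}, Comm. Pure Appl. Math. \textbf{53} (2000).

\bibitem{GJ} M. Gr\"uter and J. Jost, \emph{On embedded minimal disks in convex bodies}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{3} (1986).

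\bibitem{GLWZ} Q. Guang, M. Li, Z. Wang and X. Zhou, \emph{Min-max theory for free boundary minimal hypersurfaces II}, Math. Ann. \textbf{379} (2021).

\bibitem{IMN} K. Irie, F. C. Marques and A. Neves, \emph{Density of minimal hypersurfaces for generic metrics}, Ann. of Math. \textbf{187} (2018).

\bibitem{JM} L. Jorge and W. Meeks III, \emph{The topology of complete minimal surfaces of finite total Gaussian curvature}, Topology \textbf{22} (1983).

\bibitem{Kap} N. Kapouleas, \emph{Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, I}, J. Differential Geom. \textbf{106} (2017).

\bibitem{KUY} S. Kato, M. Umehara and K. Yamada, \emph{General existence of minimal surfaces of genus zero with catenoidal ends and prescribed flux}, Comm. Anal. Geom. \textbf{8} (2000).

\bibitem{Li} M. Li, \emph{A general existence theorem for embedded minimal surfaces with free boundary}, Comm. Pure Appl. Math. \textbf{68} (2015).

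\bibitem{LZ} M. Li and X. Zhou, \emph{Min-max theory for free boundary minimal hypersurfaces I: regularity theory}, J. Differential Geom. \textbf{118} (2021).

\bibitem{MNS} F. C. Marques, A. Neves and A. Song, \emph{Equidistribution of minimal hypersurfaces for generic metrics}, Invent. Math. \textbf{216} (2019).

\bibitem{MP} R. Mazzeo and F. Pacard, \emph{Constant mean curvature surfaces with Delaunay ends}, Comm. Anal. Geom. \textbf{9} (2001).

\bibitem{MR} S. Montiel and A. Ros, \emph{Schr\"odinger operators associated to a holomorphic map}, Lecture Notes in Math. \textbf{1481}, Springer, 1991.

\bibitem{Nec} J. Ne\v cas, \emph{Sur les normes \'equivalentes dans $W_p^{(k)}(\Omega)$ et sur la coercivit\'e des formes formellement positives}, Presses Univ. Montr\'eal, 1966.

\bibitem{Nir} L. Nirenberg, \emph{The Weyl and Minkowski problems in differential geometry in the large}, Comm. Pure Appl. Math. \textbf{6} (1953).

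\bibitem{RS} H. Reiter and J. Stegeman, \emph{Classical harmonic analysis and locally compact groups}, 2nd ed., Oxford Univ. Press, 2000.

\bibitem{Sim} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations \textbf{5} (1997).

\bibitem{Smi} K. T. Smith, \emph{Formulas to represent functions by their derivatives}, Math. Ann. \textbf{188} (1970).

\bibitem{Str} M. Struwe, \emph{On a free boundary problem for minimal surfaces}, Invent. Math. \textbf{75} (1984).

\bibitem{Tem} R. Temam, \emph{Mathematical problems in plasticity}, Gauthier-Villars, 1985.

\bibitem{Tro} J. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. \textbf{12} (2012).

\bibitem{W1} Z. Wang, \emph{Existence of minimal hypersurfaces with non-empty free boundary for generic metrics}, arXiv:1909.01787.

\bibitem{W2} Z. Wang, \emph{Existence of infinitely many free boundary minimal hypersurfaces}, J. Differential Geom. \textbf{126} (2024).

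\end{thebibliography}

\end{document}
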